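\documentclass{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[ruled, vlined, linesnumbered]{algorithm2e}
\usepackage{times}

\def\mvar{\mathcal{X}}
\def\mdom{\mathcal{D}}
\def\mcons{\mathcal{C}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\arc}{\Rightarrow}
\newcommand{\algo}[1]{\mbox{\texttt{#1}}}

\begin{document}

\mainmatter

\title{A Uniform Polynomial-Time Algorithm for Conservative Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
Bulatov proved that the conservative CSP over a fixed language $\Gamma$ is either in P or NP-complete. Carbonnel showed that the two cases can be told apart in time polynomial in $\Gamma$, and asked whether the tractable case can also be \emph{solved} in polynomial time when $\Gamma$ is part of the input. We show that it can. The algorithm assigns a value to a variable, enforces arc consistency, solves a linear system modulo~$2$, and deletes the value if either step fails. It needs no polymorphisms, and the degree of its running time does not depend on the domain or on the arities. Carbonnel's theorem follows as a special case. So does a polynomial-time algorithm for the conservative meta-problem of every linear strong Mal'tsev condition.
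\end{abstract}

\section{Introduction}

The Constraint Satisfaction Problem (CSP) asks for an assignment of values to variables that satisfies a list of constraints. It is NP-complete, but restricting the constraints to a fixed language $\Gamma$ can make it polynomial, and Bulatov~\cite{Bul17} and Zhuk~\cite{Zhuk20} have determined when this happens. Their algorithms are tailored to $\Gamma$, and their running time is exponential in the domain size. Whether a single \emph{uniform} polynomial-time algorithm handles all tractable languages is a central open problem~\cite{BHZ26,BW26,Zhuk25}.

This paper settles the problem for the \emph{conservative} CSP, written c-CSP($\Gamma$), in which each variable comes with an arbitrary list of allowed values. The dichotomy for c-CSP is due to Bulatov~\cite{Bul11}, and shorter proofs were given by Barto~\cite{Barto11} and Bulatov~\cite{Bul16}. All three proofs yield algorithms that are polynomial only when the domain is fixed.

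Carbonnel~\cite{Car16} proved that one can decide in polynomial time whether a given $\Gamma$ lies on the tractable side, and if so compute its coloured graph. His thesis~\cite{CarThesis} also constructs polymorphisms witnessing tractability (see~\cite[Section~4.8]{Brady}). These results recognize a tractable language, but they do not solve its instances in time polynomial in the size of the language. The existence of an algorithm that does so is Question~2 of~\cite{Car16}.

Several special cases are known. Singleton arc consistency solves all languages of bounded width~\cite{Kozik21}, which in the conservative setting are the tractable languages without blue edges. Conservative Mal'tsev languages are uniformly tractable~\cite{CarMaltsev}, and each of them has a CSP in $\oplus$L~\cite{BM25}. More generally, there is a uniform algorithm for languages with a conservative $k$-edge polymorphism for fixed $k$, which covers the tractable languages without red edges~\cite{Car16}. Zhuk~\cite{Zhuk25} showed that the singleton version of the relaxation BLP+AIP~\cite{BGWZ20} solves every tractable CSP on at most seven values, but fails for a non-conservative language on eight. A recent preprint~\cite{DS26} announces a polynomial-time test for Mal'tsev polymorphisms, a class incomparable with ours. We know of no earlier algorithm that handles all three colours on unbounded domains, even with the polymorphisms supplied.

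We make two contributions.
\begin{itemize}
\item[(i)] We give one polynomial-time algorithm that solves every instance over every conservatively tractable language (Theorem~\ref{thm:uniform}). This is our main result, and it answers Carbonnel's question. It also shows that singleton BLP+AIP solves all tractable conservative CSPs, on domains of any size.
\item[(ii)] We deduce a stronger form of the main theorem of~\cite{Car16}: the language can be classified \emph{and} the instance solved in time polynomial in both (Theorem~\ref{thm:main}). We also remove the semiuniformity hypothesis from the general result of~\cite{Car16} on meta-problems (Theorem~\ref{thm:meta}).
\end{itemize}

The algorithms of~\cite{Barto11,Bul16} repeatedly call themselves on smaller domains. In our approach the recursion occurs only in the correctness proof. It passes only to subproblems of a special kind, called islands, which inherit the consistency of the whole instance. To make this possible we replace the reduction of Mar\'oti used in~\cite{Bul16} by an exact description of the invariant relations over strongly connected domains (Proposition~\ref{prp:structure}). The rest of the algebra follows~\cite{Bul16}, and we indicate the correspondence as we go.

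Section~\ref{sec:prel} fixes the terminology. Section~\ref{sec:rel} studies invariant relations, and Section~\ref{sec:unif} presents the algorithm and proves (i). Section~\ref{sec:meta} derives (ii), and Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}
\label{sec:prel}

\subsection{Constraint Satisfaction Problems}

Let $\mdom$ be a finite set of values. An \emph{instance} $I$ consists of a set $\mvar$ of variables, a domain $D(x) \subseteq \mdom$ for each $x \in \mvar$, and a set $\mcons$ of constraints. A constraint $C$ has a nonempty scope $S_C \subseteq \mvar$ and a relation $R_C \subseteq \prod_{x \in S_C} D(x)$. We write $t[x]$ for an entry of a tuple $t$, $t[T]$ for its restriction to $T$, and $\pr_T R = \{t[T] \mid t \in R\}$. A \emph{solution} is a map $\phi \in \prod_x D(x)$ with $\phi[S_C] \in R_C$ for all $C$.

A \emph{language} $\Gamma$ is a finite set of relations over $\mdom$. The instances of c-CSP($\Gamma$) have arbitrary domains and take their relations from $\Gamma$. To bring them into the form above, we discard the tuples that leave the domains or disagree on a repeated variable, and merge repeated positions. Whenever a domain is reduced, the relations are restricted accordingly. As in~\cite{Car16}, $\mdom$ and all relations are listed explicitly. The size of $I$ is $\|I\| = \sum_x |D(x)| + \sum_C |S_C||R_C|$.

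A \emph{subinstance} of $I$ has the same variables and scopes as $I$, and its domains and relations are subsets of those of $I$. An instance is \emph{1-minimal}, or arc consistent, if its domains are nonempty and $\pr_x R_C = D(x)$ whenever $x \in S_C$. Deleting unsupported values until none remain either empties a domain or produces the largest 1-minimal subinstance.

\subsection{Polymorphisms}

A \emph{polymorphism} of $\Gamma$ is an operation on $\mdom$ under which every relation of $\Gamma$ is closed, the operation being applied coordinatewise. An operation is \emph{conservative} if it always returns one of its arguments. On a two-element set, the \emph{semilattice} operations are $\min$ and $\max$, the \emph{majority} operation returns the repeated value among its three arguments, and the \emph{minority} operation is $x+y+z$ modulo $2$.

We use the usual notions of subalgebra, congruence and quotient. A congruence is \emph{proper} if it has at least two classes. A relation $R \subseteq \prod_i E_i$ is \emph{subdirect} if $\pr_i R = E_i$ for all $i$, and \emph{full} if it is the whole product. A subdirect $R \subseteq E \times F$ is \emph{linked} if it is connected as a bipartite graph. If $R$ is a subdirect subalgebra of $E \times F$, its connected components define congruences $\lambda_E$ and $\lambda_F$, and $R$ induces an isomorphism $E/\lambda_E \to F/\lambda_F$. These \emph{linking congruences} are proper unless $R$ is linked.

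\subsection{Conservative Constraint Satisfaction}

A pair $B = \{a,b\} \subseteq \mdom$ is \emph{red} if some conservative polymorphism of $\Gamma$ is a semilattice operation on $B$. It is \emph{yellow} if it is not red and some conservative polymorphism is the majority operation on $B$. It is \emph{blue} if it is neither red nor yellow and some conservative polymorphism is the minority operation on $B$. The \emph{coloured graph} of $\Gamma$ records these colours, together with the semilattice operations available on each red pair. We call $\Gamma$ \emph{conservatively tractable} if every pair has a colour.

\begin{theorem}[\cite{Bul11}]
\label{thm:dich}
For a fixed language $\Gamma$, c-CSP($\Gamma$) is in P if $\Gamma$ is conservatively tractable, and NP-complete otherwise.
\end{theorem}

We will not use the first half of this theorem, of which we obtain a new proof. We will rely on the following result.

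\begin{theorem}[Three Operations Theorem~\cite{Bul11}]
\label{thm:three}
A conservatively tractable language has conservative polymorphisms $f(x,y)$, $g(x,y,z)$ and $h(x,y,z)$ that behave as follows on every pair.
\begin{itemize}
\item On a red pair, $f$ is a semilattice operation, and $g$ and $h$ both equal $f(f(x,y),z)$.
\item On a yellow pair, $g$ is the majority operation, and $f$ and $h$ return their first argument.
\item On a blue pair, $h$ is the minority operation, and $f$ and $g$ return their first argument.
\end{itemize}
\end{theorem}

An instance is \emph{conservatively tractable} if the set of its relations is. This property is kept when we restrict domains, project constraints, merge repeated positions or add equality constraints, because all conservative polymorphisms survive these changes.

\subsection{Meta-problems and identities}
\label{sec:ident}

A \emph{linear strong Mal'tsev condition} $\mathcal{M}$ is a finite set of identities of the form $p(x_1,\ldots,x_k) \approx p'(y_1,\ldots,y_l)$ or $p(x_1,\ldots,x_k) \approx y$, where $p,p'$ are operation symbols and the variables need not be distinct. Its \emph{conservative meta-problem} is to decide whether a given language has conservative polymorphisms satisfying $\mathcal{M}$.

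The search for such polymorphisms is itself a CSP~\cite{JCG97,CL17}. The \emph{conservative indicator problem} of order $k$ has a variable with domain $\{a_1,\ldots,a_k\}$ for each $(a_1,\ldots,a_k) \in \mdom^k$. For each $R \in \Gamma$ and $t_1,\ldots,t_k \in R$, it imposes $R$ on the variables $(t_1[i],\ldots,t_k[i])$, where $i$ ranges over the coordinates of $R$. Its solutions are the $k$-ary conservative polymorphisms of $\Gamma$.

Take one copy of this instance for each symbol of $\mathcal{M}$, and express the identities by equality constraints and domain restrictions. The result is denoted $\mathcal{P}^c_{\mathcal{M}}(\Gamma)$. For fixed $\mathcal{M}$ it has polynomial size, and it is conservatively tractable whenever $\Gamma$ is.

\section{Invariant Relations in Conservative Languages}
\label{sec:rel}

In this section we fix operations $f,g,h$ as in Theorem~\ref{thm:three}. An \emph{algebra} is a nonempty subalgebra of a finite power of $(\mdom;f,g,h)$, or a quotient of one. A relation is \emph{invariant} if it is closed under $f$, $g$ and $h$. Every subset of $\mdom$ is invariant. Invariance is preserved by products, intersections, projections and compositions. Since the operations are idempotent, it is also preserved by fixing some coordinates to constants.

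\subsection{Arcs and linked relations}

In any algebra, we call a two-element subalgebra red, yellow or blue if $f,g,h$ act on it as Theorem~\ref{thm:three} prescribes for that colour. There is an \emph{arc} $a \arc b$ if $\{a,b\}$ is blue, or if it is red and $f(a,b) = b$. So a blue pair carries two arcs, a red pair one, and a yellow pair none. An algebra is \emph{strong} if its arcs form a strongly connected digraph.

A homomorphism sends an arc to an arc or to a point, so quotients of strong algebras are strong. Two distinct tuples form a red (blue) arc if they form a red (blue) arc in every coordinate where they differ.

Let $q(x,y) = h(x,x,y)$. If $a \arc b$ then $q(a,b) = b$, and if this arc is red then also $q(b,a) = b$. If $a,b \in \mdom$ and there is no arc $a \arc b$, then $q(a,b) = a$.

The next two lemmas are special cases of arguments in~\cite{Bul16}. The second is also closely related to the Absorption Theorem of~\cite{BK12}.

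\begin{lemma}
\label{lem:corner}
Let $a \arc a'$ and $b \arc b'$ be arcs in two algebras. If one of them is red, then $(a',b')$ is obtained by applying $q$ to $(a,b')$ and $(a',b)$ in a suitable order. If both are blue, then $(a',b') = h((a,b'),(a,b),(a',b))$.
\end{lemma}

\begin{proof}
If $b \arc b'$ is red, then $q((a,b'),(a',b)) = (a',b')$. If $a \arc a'$ is red, then $q((a',b),(a,b')) = (a',b')$. If both are blue, then $h(a,a,a') = a'$ and $h(b',b,b) = b'$. \qed
\end{proof}

\begin{lemma}
\label{lem:linked}
If $E$ and $F$ are strong, then every invariant, subdirect and linked relation $R \subseteq E \times F$ is full.
\end{lemma}

\begin{proof}
We treat three cases of increasing generality, each for arbitrary strong $E$ and $F$.

First suppose that $\{a\} \times F \subseteq R$ for some $a$. Let $a \arc a'$. The set of neighbours of $a'$ is nonempty, and by Lemma~\ref{lem:corner} no arc leaves it, so it is all of $F$. As $E$ is strong, $R$ is full.

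Next suppose that any two elements of $F$ have a common neighbour. Assume that any $k \geq 2$ elements of $F$ have one, and fix $b_1,\ldots,b_{k-1} \in F$. The relation
\[ \{(y,z) \in F^2 \mid b_1,\ldots,b_{k-1},y,z \text{ have a common neighbour}\} \]
is invariant, symmetric and contains $\{b_1\} \times F$. It is therefore full by the first case, so any $k+1$ elements have a common neighbour. By induction all of $F$ has a common neighbour, and the first case applies to $R$.

In general, let $T \subseteq F^2$ consist of the pairs with a common neighbour. It is invariant, reflexive and symmetric. Since $R$ is linked, the $m$-fold composition $T^m$ is full for some power of two $m$. If $T^{2j}$ is full, then the second case applies to $T^j$, which is thus full. Hence $T$ is full, and the second case applies to $R$. \qed
\end{proof}

\subsection{Relations over strong domains}

For every strong set $A \subseteq \mdom$ with $|A| \geq 2$, fix a maximal proper congruence of $A$ and call its classes \emph{blocks}. Let $R \subseteq \prod_i A_i$ be an invariant subdirect relation over such sets. Coordinates $i$ and $j$ are \emph{matched} in $R$ if the pairs (block of $t[i]$, block of $t[j]$), for $t \in R$, form the graph of a bijection. This is an equivalence relation on the coordinates.

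A \emph{bundle} is such a relation $E$ in which all coordinates are matched. Two tuples of $E$ have entries in the same block either at every coordinate or at none. This defines a congruence $\theta_E$, whose classes we also call blocks. The quotient $E/\theta_E$ is isomorphic to the algebra of blocks of each $A_i$. In particular it is conservative and strong, and $\theta_E$ is a maximal proper congruence.

\begin{lemma}
\label{lem:bundle}
Let $E$ be a bundle.
\begin{itemize}
\item[(a)] Suppose that $f$, $g$ or $h$ is applied to elements of $E$ and the result lies in a block $K$. If all the arguments lying in $K$ are equal to $e$, then the result is $e$.
\item[(b)] If $K \arc L$ in $E/\theta_E$, then for all $e \in K$ and $e' \in L$ there is an arc $e \arc e'$ of the same colour. Moreover, $E$ is strong.
\item[(c)] Every proper congruence of $E$ is contained in $\theta_E$.
\end{itemize}
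\end{lemma}

\begin{proof}
(a) At each coordinate the result is the entry of some argument. It lies in the block corresponding to $K$, so that argument belongs to $K$.

(b) By (a), $\{e,e'\}$ is a subalgebra, and the quotient map sends it isomorphically onto $\{K,L\}$. Any two blocks, equal or not, are joined by a directed walk of positive length. Such a walk lifts to $E$ with arbitrary endpoints in these blocks.

(c) Let $\lambda$ be a congruence not contained in $\theta_E$. By maximality, the join of $\lambda$ and $\theta_E$ is $E^2$. Hence the composition $\theta_E \circ \lambda$, which contains both, is linked. It is full by Lemma~\ref{lem:linked}, so every block meets every $\lambda$-class.

Take blocks $K \arc L$ and any $e \in K$, $e' \in L$. Choose $c \in K$ with $c \equiv e'$ and $c' \in L$ with $c' \equiv e$, where $\equiv$ stands for $\lambda$. If the arc is red, then
\[ e' = f(e,e') \equiv f(c',c) = c' \equiv e. \]
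If it is blue, then (a) and (b) give
\[ e' = h(e,c,e') \equiv h(e,e',e') = e. \]
So $K$ lies within one $\lambda$-class. As $K$ meets every class, $\lambda$ is not proper. \qed
\end{proof}

\begin{lemma}
\label{lem:binary}
Let $E$ and $F$ be bundles. An invariant subdirect relation $R \subseteq E \times F$ either is full or induces a bijection between the blocks of $E$ and the blocks of $F$.
\end{lemma}

\begin{proof}
If $R$ is not full, then by Lemma~\ref{lem:linked} its linking congruences $\lambda_E,\lambda_F$ are proper. By Lemma~\ref{lem:bundle}(c), $\theta_E/\lambda_E$ and $\theta_F/\lambda_F$ are the largest proper congruences of $E/\lambda_E$ and $F/\lambda_F$. The isomorphism induced by $R$ must send one to the other. \qed
\end{proof}

A bundle is \emph{affine} if it has exactly two blocks. These blocks form a blue pair, since the quotient is strong. We label them $0$ and $1$ arbitrarily, so that $h$ acts on labels as addition in $\Ftwo$.

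Now let $R \subseteq \prod_i A_i$ be any invariant subdirect relation over strong sets of size at least two. Its projections onto the classes of matched coordinates are bundles $E_1,\ldots,E_k$, and we view $R$ as a subdirect relation in $E_1 \times \cdots \times E_k$. Let $P$ be the set of indices $j$ for which $E_j$ is affine. For $u \in \prod_j E_j$, let $\pi(u) \in \Ftwo^P$ be the vector of labels of its affine coordinates. The set $\pi(R)$ is closed under $x+y+z$, so it is an affine subspace. We show that this subspace is the only interaction between the bundles.

\begin{proposition}
\label{prp:structure}
$R = \{ u \in E_1 \times \cdots \times E_k \mid \pi(u) \in \pi(R) \}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:binary}, the projection of $R$ onto any two of the bundles is full. This proves the claim for $k \leq 2$. Let $k \geq 3$, and assume the claim for all projections of $R$ onto fewer bundles.

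\smallskip\noindent\emph{Case 1: $\pi(R) \neq \Ftwo^P$.} The labels satisfy a nontrivial linear equation on $R$. As $R$ is subdirect, the equation involves at least two coordinates, say $1$ and $2$. Since $\pr_{1,2}R$ is full, the direction space of $\pi(R)$ contains vectors $\delta^1$ and $\delta^2$ whose first two entries are $(1,0)$ and $(0,1)$ respectively. Put $\delta^3 = \delta^1 + \delta^2$, and set $\delta^i[j] = 0$ for $j \notin P$.

Let $u$ satisfy $\pi(u) \in \pi(R)$. For $i \in \{1,2,3\}$, obtain $v^i$ from $u$ by replacing $u[j]$ with an element of the opposite block wherever $\delta^i[j] = 1$. Then $\pi(v^i) \in \pi(R)$. Choose $l \in \{1,2\}$ with $\delta^i[l] = 1$. By induction, some $t^i \in R$ agrees with $v^i$ outside coordinate $l$. The equation forces $t^i[l]$ into the same block as $v^i[l]$.

At each coordinate $j$, either none or exactly two of the $\delta^i[j]$ equal $1$. So either all three $t^i[j]$ equal $u[j]$, or one equals $u[j]$ and the other two lie in the opposite block. By Lemma~\ref{lem:bundle}(a), $u = h(t^1,t^2,t^3) \in R$.

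\smallskip\noindent\emph{Case 2: $\pi(R) = \Ftwo^P$.} By induction, every projection of $R$ onto $k-1$ bundles is full. Suppose for a contradiction that $R$ is not full. An \emph{$(i,j)$-section} is a relation in $E_i \times E_j$ obtained from $R$ by fixing all other coordinates. Every section is invariant and subdirect.

We claim that no section is full. Suppose that the $(i,j)$-section at a tuple $c$ is full, and let $l \notin \{i,j\}$. For $b \in E_j$, consider the $(l,i)$-section in which coordinate $j$ is fixed to $b$ and the remaining coordinates are fixed as in $c$. It contains $\{c[l]\} \times E_i$, so it is full by Lemma~\ref{lem:linked}. As $b$ is arbitrary, the $(i,j)$-section stays full when $c[l]$ is changed. Changing one coordinate at a time, we find that all $(i,j)$-sections are full, and then so is $R$. This proves the claim. By Lemma~\ref{lem:binary}, every section induces a bijection between blocks.

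Let $Q_j = E_j/\theta_{E_j}$, and let $\bar R$ be the image of $R$ in $\prod_j Q_j$. We show that
\begin{equation}
\label{eq:latin}
\text{any choice of blocks in $k-1$ coordinates extends to exactly one tuple of } \bar R.
\end{equation}
Existence is clear. For uniqueness, let $s,t \in R$ have the same blocks outside coordinate $i$. For each $j \neq i$ in turn, replace $s[j]$ by $t[j]$ and choose $s[i]$ anew so that $s$ remains in $R$. Each step takes place in an $(i,j)$-section and keeps the block at $j$, so it keeps the block at $i$. At the end $s$ and $t$ agree outside $i$. They then lie in a common section, and have the same block at $i$.

Fix blocks in coordinates $4,\ldots,k$. By~(\ref{eq:latin}), what remains of $\bar R$ is the invariant graph of a map $\Lambda : Q_1 \times Q_2 \to Q_3$ that is injective in each argument. Fix an arc $b \arc b'$ of $Q_2$, and let $a \arc a'$ be any arc of $Q_1$. Apply the operation given by Lemma~\ref{lem:corner} to the corresponding triples of the graph of $\Lambda$. Since $Q_3$ is conservative, $\Lambda(a',b')$ is one of the values $\Lambda(a,b')$, $\Lambda(a',b)$, $\Lambda(a,b)$, and it is one of the first two if either arc is red. Injectivity rules out the first two. Hence $a \arc a'$ is blue and $\Lambda(a',b') = \Lambda(a,b)$, so $a'$ is determined by $a$.

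The arcs of $Q_1$ thus form a symmetric, strongly connected digraph of out-degree one, which means that $|Q_1| = 2$. By symmetry every $E_j$ is affine. But then $\bar R = \pi(R) = \Ftwo^k$, contradicting~(\ref{eq:latin}). \qed
\end{proof}

This gives a short proof of a connectivity property from~\cite{Bul16}.

\begin{corollary}
\label{cor:strong}
Every invariant subdirect relation over strong subsets of $\mdom$ is strong.
\end{corollary}

\begin{proof}
We may drop the coordinates that take only one value and apply Proposition~\ref{prp:structure}. Call $v \in R$ a \emph{flip} of $u \in R$ if $v \neq u$ and they differ only at affine coordinates where their labels differ. Then $\{u,v\}$ is blue.

From any tuple, at most one flip leads to any prescribed value of $\pi$ in $\pi(R)$. It remains to connect tuples $u,u' \in R$ that have the same labels and differ in one coordinate $j$. If $E_j$ is not affine, follow a directed path in $E_j$ and keep the other coordinates fixed. If $E_j$ is affine, the direction space of $\pi(R)$ contains some $\delta$ with $\delta[j] = 1$. A flip $v$ of $u$ with $\pi(v) = \pi(u) + \delta$ is also a flip of $u'$, so $u \arc v \arc u'$. \qed
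\end{proof}

\subsection{Relations over arbitrary domains}

A \emph{sink} of a nonempty set $D \subseteq \mdom$ is a strongly connected component $Z$ of the digraph $(D,\arc)$ that no arc leaves. Sinks are strong, and every element of $D$ can reach one. If $a \in Z$ and $b \in D \setminus Z$, then $\{a,b\}$ is yellow or $b \arc a$ is red. In both cases
\begin{equation}
\label{eq:sink}
q(a,b) = a \qquad\text{and}\qquad g(b,a,a) = g(a,b,a) = g(a,a,b) = a.
\end{equation}
Sinks are the as-components of~\cite{Bul16}. The three results of this subsection are, up to formulation, the path extension, rectangularity and Chinese remainder lemmas of that paper; rectangularity is also central to~\cite{Barto11}. We include proofs to keep the argument complete.

\begin{lemma}
\label{lem:lift}
Let $R \subseteq \prod_{i \in S} D_i$ be invariant, $t \in R$ and $T \subseteq S$. Suppose that $s$ is reachable from $t[T]$ in $\pr_T R$. Then there is $t' \in R$ with $t'[T] = s$ such that, for all $i$, if $t[i]$ lies in a sink of $D_i$ then $t'[i]$ lies in the same sink.
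\end{lemma}

\begin{proof}
It suffices to treat one arc $t[T] \arc s$. Extend $s$ to a tuple $s' \in R$ and put $t' = q(t,s')$. The last assertion follows from~(\ref{eq:sink}) and conservativity. \qed
\end{proof}

For the next two propositions, let $R \subseteq \prod_{i \in S} D_i$ be invariant, and for each $i$ let $Z_i$ be a sink of $D_i$ with $Z_i \subseteq \pr_i R$. For $T \subseteq S$ put
\[ R_T = \pr_T R \cap \prod_{i \in T} Z_i. \]
Coordinates $i$ and $j$ belong to the same \emph{strand} if, for all $t \in R$, we have $t[i] \in Z_i$ exactly when $t[j] \in Z_j$.

\begin{proposition}
\label{prp:rect}
If $R_S \neq \emptyset$, then $R_S$ is the product of the relations $R_T$ over all strands $T$.
\end{proposition}

\begin{proof}
Applying Lemma~\ref{lem:lift} to paths in $Z_i$ shows that $R_S$ is subdirect in $\prod_i Z_i$. For nonempty $T$, the relation $R_T \supseteq \pr_T R_S$ is then subdirect in $\prod_{i \in T} Z_i$, hence strong by Corollary~\ref{cor:strong}. A second application of Lemma~\ref{lem:lift} gives $\pr_T R_S = R_T$.

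Let $t \in R$ be such that $T = \{i \mid t[i] \in Z_i\}$ and $U = S \setminus T$ are both nonempty. We claim that $R_S = R_T \times R_U$. Otherwise, by Lemma~\ref{lem:linked}, the linking congruence $\lambda$ on $R_T$ is proper. Let $a = t[T]$. As $R_T$ is strong, some arc $a' \arc a''$ enters the $\lambda$-class of $a$ from outside. Take $(a',b) \in R_S$. By~(\ref{eq:sink}) and conservativity,
\[ q((a',b),t) = (q(a',a),b) \in R_S. \]
So $q(a',a)$ is $\lambda$-related to $a'$. It is also $\lambda$-related to $q(a',a'') = a''$, a contradiction.

Say that $T \subseteq S$ \emph{splits} if for all $u,v \in R_S$, the tuple equal to $u$ on $T$ and to $v$ elsewhere is in $R_S$. The sets that split are closed under complement and intersection. By the claim, they include $\{i \mid t[i] \in Z_i\}$ for every $t \in R$. Hence every strand splits, and $R_S$ is the product of its projections onto the strands. \qed
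\end{proof}

\begin{proposition}
\label{prp:pairs}
If $R_{\{i,j\}} \neq \emptyset$ for all $i,j \in S$, then $R_S \neq \emptyset$.
\end{proposition}

\begin{proof}
We use induction on $|S|$, the case $|S| \leq 2$ being trivial. Let $S = \{1,\ldots,n\}$ with $n \geq 3$, and suppose that $R_S = \emptyset$. By induction, for each $i$ there is $t^i \in R$ with $t^i[j] \in Z_j$ for all $j \neq i$. Necessarily $t^i[i] \notin Z_i$. Let
\[ R' = \pr_{1,2,3}\,\{t \in R \mid t[l] \in Z_l \text{ for all } l > 3\}. \]
This relation is invariant and disjoint from $Z_1 \times Z_2 \times Z_3$. For $i \leq 3$, Lemma~\ref{lem:lift} applied to some $t^j$ with $j \leq 3$ and $j \neq i$ gives $Z_i \subseteq \pr_i R'$.

The tuple $t^3$ shows that $\pr_{1,2}R'$ meets $Z_1 \times Z_2$, and $t^1$ shows that it has two strands. So $Z_1 \times Z_2 \subseteq \pr_{1,2}R'$ by Proposition~\ref{prp:rect}. The same holds for the other two pairs of coordinates. Given any $a_i \in Z_i$, the relation $R'$ therefore contains tuples $(b_1,a_2,a_3)$, $(a_1,b_2,a_3)$ and $(a_1,a_2,b_3)$, and $b_i \notin Z_i$. By~(\ref{eq:sink}), $g$ maps these to $(a_1,a_2,a_3) \in R'$, a contradiction. \qed
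\end{proof}

\section{A Uniform Algorithm}
\label{sec:unif}

The \emph{parity system} of an instance is the following linear system over $\Ftwo$. It has an unknown $w_{x,a}$ for each $a \in D(x)$ and an unknown $w_{C,t}$ for each $t \in R_C$, which we call \emph{weights}.
\begin{align*}
\sum_{a \in D(x)} w_{x,a} &= 1 && (x \in \mvar),\\
\sum_{t \in R_C,\; t[x] = a} w_{C,t} &= w_{x,a} && (C \in \mcons,\ x \in S_C,\ a \in D(x)).
\end{align*}
This is the usual affine relaxation~\cite{BGWZ20} taken modulo $2$. The equations imply that $\sum_t w_{C,t} = 1$ for each $C$. A solution of the parity system of a subinstance extends by zeros to a solution for the whole instance.

\begin{definition}
A witness for $a \in D(x)$ is a 1-minimal subinstance in which $x$ has domain $\{a\}$ and whose parity system is solvable. An instance is stable if its domains are nonempty and every value of every variable has a witness.
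\end{definition}

To test for a witness, set $D(x) = \{a\}$, enforce 1-minimality and apply Gaussian elimination. This test is exact, because any witness is contained in the largest 1-minimal subinstance. The algorithm \algo{Filter} repeats it in the manner of singleton arc consistency~\cite{DB97}. In the notation of~\cite{Zhuk25}, it is $\mathrm{Singl}(\mathrm{AC}+\mathrm{AIP})$ with $\Ftwo$ in place of the integers.

\begin{algorithm}[h]
\caption{\algo{Filter}}
\While{some value $a \in D(x)$ has no witness}{
  remove $a$ from $D(x)$, together with all tuples $t$ such that $t[x] = a$\;
}
accept if all domains are nonempty, and reject otherwise\;
\end{algorithm}

A solution $\phi$, viewed as a subinstance with singleton domains and relations, is a witness for each value $\phi(x)$. So \algo{Filter} never loses a solution. It performs $O(\|I\|^2)$ tests, each on a system with $O(\|I\|)$ unknowns and equations, and so runs in $O(\|I\|^5)$ steps. When it accepts, the remaining instance is stable. Our task is to show that a stable, conservatively tractable instance has a solution.

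A \emph{walk} $p$ from $x_0$ to $x_m$ is a sequence $x_0,C_1,x_1,\ldots,C_m,x_m$ with $x_{i-1},x_i \in S_{C_i}$ for all $i$. Its relation $\rho_p \subseteq D(x_0) \times D(x_m)$ is the composition of the relations $\{(t[x_{i-1}],t[x_i]) \mid t \in R_{C_i}\}$. In a 1-minimal instance, $\rho_p$ is subdirect.

\begin{lemma}
\label{lem:cycle}
A stable instance is 1-minimal. Moreover, $(a,a) \in \rho_p$ for every walk $p$ from a variable $x$ to itself and every $a \in D(x)$.
\end{lemma}

\begin{proof}
A witness for $a \in D(x)$ contains a tuple with $t[x] = a$ in every constraint on $x$. This gives 1-minimality. Since the witness is itself 1-minimal, we can follow $p$ inside it starting from $a$. We end in its domain for $x$, which is $\{a\}$. \qed
\end{proof}

We now define the subproblems used in the induction. Let $Y \subseteq \mvar$ be nonempty, and let $B = (B_y)_{y \in Y}$ be a family of nonempty sets $B_y \subseteq D(y)$. Variables $x,y \in Y$ are \emph{tied} if there is a constraint $C$ with $x,y \in S_C$ such that, for all $t \in R_C$, we have $t[x] \in B_x$ exactly when $t[y] \in B_y$. The family $B$ is an \emph{island} if the graph of ties on $Y$ is connected.

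The instance $I[B]$ has variables $Y$ and domains $B_y$. For each constraint $C$ whose scope meets $Y$, it has a constraint with scope $S_C \cap Y$ and relation
\[ \pr_{S_C \cap Y}R_C \cap \prod_{y \in S_C \cap Y} B_y. \]
If the relations of $I$ are invariant, then so are those of $I[B]$.

\begin{lemma}
\label{lem:island}
If $I$ is stable and $B$ is an island, then $I[B]$ is stable.
\end{lemma}

\begin{proof}
Let $x \in Y$ and $a \in B_x$. Let $J$ be a witness for $a$ in $I$, with domains $D_J$. Suppose that $D_J(y) \subseteq B_y$ and that $y$ is tied to $z$ by a constraint $C$. Every $b \in D_J(z)$ occurs in a tuple $t$ of $C$ that belongs to $J$. Then $t[y] \in B_y$, and so $b \in B_z$. Starting from $D_J(x) = \{a\}$ and using connectivity, we get $D_J(y) \subseteq B_y$ for all $y \in Y$.

The projection of $J$ onto $Y$ is therefore a 1-minimal subinstance of $I[B]$. Its parity system is solved by keeping the weights of the values and giving each projected tuple the sum of the weights of its preimages in $J$. So it is a witness for $a$ in $I[B]$. \qed
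\end{proof}

The next lemma is proved in~\cite{Bul16} for 3-minimal instances. Working with walks instead of pairs of variables, as is done for majority operations in~\cite{CDG13}, lets us use stability instead.

\begin{lemma}
\label{lem:sinks}
Let $I$ be a stable instance with invariant relations. There are sinks $Z_x$ of $D(x)$, for $x \in \mvar$, such that $R_C$ meets $\prod_{x \in S_C} Z_x$ for every constraint $C$.
\end{lemma}

\begin{proof}
We choose the sinks one at a time. With $W$ the set of variables treated so far, we maintain that $\rho_p$ meets $Z_x \times Z_y$ for all $x,y \in W$ and every walk $p$ from $x$ to $y$.

Let $z \notin W$. By Lemma~\ref{lem:cycle}, walks from $z$ to itself satisfy the condition for any choice of $Z_z$. There are finitely many distinct pairs $(x,\rho_p)$ with $x \in W$ and $p$ a walk from $z$ to $x$. List them as $(x_1,\rho_1),\ldots,(x_m,\rho_m)$. If $m = 0$, any sink will do. Otherwise consider the invariant subdirect relation
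\[ Q = \{(c,a_1,\ldots,a_m) \mid (c,a_i) \in \rho_i \text{ for all } i\} \subseteq D(z) \times \prod_{i} D(x_i). \]
For $i \neq j$, its projection onto $(a_i,a_j)$ is the relation of a walk from $x_i$ to $x_j$ through $z$, and so meets $Z_{x_i} \times Z_{x_j}$. Proposition~\ref{prp:pairs}, applied to the last $m$ coordinates, gives a tuple of $Q$ with $a_i \in Z_{x_i}$ for all $i$. Its first entry can reach some sink $Z_z$ of $D(z)$. By Lemma~\ref{lem:lift}, $Q$ meets $Z_z \times \prod_i Z_{x_i}$. The condition now holds for the walks from $z$ to $W$, and hence for their reversals.

Once $W = \mvar$, the walks of length one show that every $R_C$ satisfies the hypothesis of Proposition~\ref{prp:pairs}. \qed
\end{proof}

We can now prove that stability is enough. The first case of the proof is the decomposition into strands of~\cite{Bul16}. The second splits the instance along the blocks of a congruence, an idea that also appears in~\cite{Bul17,Zhuk20}. Here Proposition~\ref{prp:structure} lets us solve the pieces independently and assemble them with one solution of the parity system.

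\begin{proposition}
\label{prp:stable}
Every stable, conservatively tractable instance has a solution.
\end{proposition}

\begin{proof}
Fix $f,g,h$ as in Theorem~\ref{thm:three}. We prove the claim for all stable instances $I$ with invariant relations, by induction on $\sum_x |D(x)|$. By Lemma~\ref{lem:island}, we may assume that $I[B]$ has a solution for every island $B$ with $\sum_{y \in Y} |B_y| < \sum_{x \in \mvar} |D(x)|$.

\smallskip\noindent\emph{Case 1: some domain is not strong.} Choose sinks $Z_x$ by Lemma~\ref{lem:sinks}. At least one of them is a proper subset of its domain. Consider the graph of ties on $\mvar$ defined by the family $(Z_x)$. For each connected component $Y$, the family $(Z_y)_{y \in Y}$ is an island, and the corresponding instance has a solution by induction. Let $\phi$ be the union of these solutions.

Let $C$ be a constraint and $T$ a strand of $R_C$. The variables of $T$ are pairwise tied, so they lie in one component. Hence $\phi[T] \in \pr_T R_C \cap \prod_{x \in T} Z_x$. By Proposition~\ref{prp:rect}, $\phi[S_C] \in R_C$.

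\smallskip\noindent\emph{Case 2: every domain is strong.} Let $\mvar'$ be the set of variables with at least two values, and give every other variable its only value. A constraint $C$ is then satisfied if its scope avoids $\mvar'$, and otherwise it suffices to satisfy $R'_C = \pr_{S_C \cap \mvar'}R_C$.

Join two variables of $\mvar'$ if they are matched in some $R'_C$. Let $Y$ be a connected component of this graph, and fix $r \in Y$. Call a walk \emph{matched} if each of its steps $x_{i-1},C_i,x_i$ joins variables matched in $R'_{C_i}$. A matched walk $p$ from $r$ to $y$ induces a bijection from the blocks of $D(r)$ to those of $D(y)$, and this bijection sends the block of $a$ to the block of $b$ whenever $(a,b) \in \rho_p$. By Lemma~\ref{lem:cycle}, closed matched walks induce the identity. So the bijection depends only on $y$, and we denote it by $\beta_y$.

For every block $K$ of $D(r)$, matched variables are tied with respect to the family $(\beta_y(K))_{y \in Y}$. This family is thus an island, and by induction the corresponding instance has a solution $\phi_{Y,K}$.

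It remains to choose one block $K$ for each $Y$. The parity system of $I$ has a solution $w$, since that of any witness does. Define the weight of a block of $D(x)$ as the sum of the $w_{x,a}$ over its elements. If $x$ and $y$ are matched in $R'_C$, then corresponding blocks have equal weight, because both weights are the sum of $w_{C,t}$ over the same set of tuples. The weights of the blocks of $D(r)$ sum to $1$, so we can choose a block $K$ of weight $1$. Then $\beta_y(K)$ has weight $1$ for every $y \in Y$. Let $\phi$ be the union of the chosen solutions $\phi_{Y,K}$.

Consider a constraint $C$ whose scope meets $\mvar'$. Let $E_1,\ldots,E_k$ be the bundles of $R'_C$ and $\pi$ the associated map to labels. Each class of matched coordinates lies in one component $Y$, so $u = \phi[S_C \cap \mvar']$ belongs to $E_1 \times \cdots \times E_k$. We claim that
\[ \pi(u) = \sum_{t \in R_C} w_{C,t}\, \pi(t[S_C \cap \mvar']). \]
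Let $E_j$ be affine and let $x$ be one of its variables. The $j$th entry of the right-hand side is the weight of the block of $D(x)$ labelled $1$. Exactly one of the two blocks of $D(x)$ has weight $1$, and it contains $\phi(x)$. So this entry is the label of $\phi(x)$, as claimed.

Since $\sum_t w_{C,t} = 1$, the vector $\pi(u)$ is an affine combination of elements of $\pi(R'_C)$, and so belongs to $\pi(R'_C)$. By Proposition~\ref{prp:structure}, $u \in R'_C$. \qed
\end{proof}

\begin{theorem}
\label{thm:uniform}
\algo{Filter} decides every conservatively tractable instance $I$ in $O(\|I\|^5)$ steps. Moreover, there is a polynomial-time algorithm \algo{Solve} that, given an arbitrary instance, returns a solution, reports correctly that there is none, or reports correctly that the instance is not conservatively tractable.
\end{theorem}

\begin{proof}
\algo{Filter} preserves the set of solutions and only restricts domains. If it accepts a conservatively tractable instance, the remaining instance is stable and conservatively tractable, and has a solution by Proposition~\ref{prp:stable}.

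\algo{Solve} first runs \algo{Filter}, and reports that there is no solution if it rejects. It then treats the variables in turn. For each variable $x$ it looks for a value $a$ such that \algo{Filter} accepts the current instance with $D(x) = \{a\}$, and continues with the filtered instance. If every variable receives a value, the final instance is 1-minimal with singleton domains, so it describes a solution. If the input is conservatively tractable, then the current instance always has a solution and a suitable $a$ exists. So when none exists, \algo{Solve} may report that the input is not conservatively tractable. It calls \algo{Filter} at most $\|I\|+1$ times. \qed
\end{proof}

\begin{corollary}
The algorithms $\mathrm{Singl}(\mathrm{AC}+\mathrm{AIP})$ and $\mathrm{Singl}(\mathrm{BLP}+\mathrm{AIP})$ of~\cite{Zhuk25} solve c-CSP($\Gamma$) for every conservatively tractable $\Gamma$.
\end{corollary}

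\begin{proof}
Both algorithms accept satisfiable instances. Suppose that one of them accepts. Then for each remaining value $a \in D(x)$, it has found a 1-minimal subinstance with $D(x) = \{a\}$ whose affine relaxation has an integer solution. (For BLP, this subinstance is the support of a solution of the linear program.) Reducing modulo $2$ gives a witness. So the remaining instance is stable, and Proposition~\ref{prp:stable} applies. \qed
\end{proof}

\section{Deciding the Dichotomy and Other Meta-problems}
\label{sec:meta}

It is known that a uniform algorithm can be run on an indicator problem to solve a meta-problem, because any polymorphism that it returns is genuine whether or not the input satisfies the promise~\cite{CL17}. Applying this to \algo{Solve} gives the following strengthening of the main theorem of~\cite{Car16}. The proof does not use that theorem.

\begin{theorem}
\label{thm:main}
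There is a polynomial-time algorithm that, given a language $\Gamma$ and an instance $I$ of c-CSP($\Gamma$), decides whether $\Gamma$ is conservatively tractable. If it is, the algorithm returns the coloured graph of $\Gamma$, decides whether $I$ has a solution, and finds one if it does.
\end{theorem}

\begin{proof}
For each pair $B \subseteq \mdom$, consider the two semilattice operations, the majority operation and the minority operation on $B$. For each of them, build the conservative indicator problem of the right order, restrict the domains so that its solutions agree with this operation on $B$, and run \algo{Solve}.

Every solution found is a conservative polymorphism of $\Gamma$. So if we find at least one for every pair, then $\Gamma$ is conservatively tractable. Conversely, if $\Gamma$ is conservatively tractable then so are all these instances, and \algo{Solve} finds a solution of each satisfiable one. This decides tractability and, in the tractable case, determines the coloured graph. Finally, we run \algo{Solve} on $I$. \qed
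\end{proof}

The conservative meta-problem for $\mathcal{M}$ is shown in~\cite{Car16} to be polynomial provided that $\mathcal{M}$ has a \emph{semiuniform} algorithm, that is, one that runs in polynomial time when suitable polymorphisms are given with the instance. No such hypothesis is needed.

\begin{theorem}
\label{thm:meta}
For every fixed linear strong Mal'tsev condition $\mathcal{M}$, one can decide in polynomial time whether a given language has conservative polymorphisms satisfying $\mathcal{M}$, and compute them if so.
\end{theorem}

\begin{proof}
If $\mathcal{M}$ is satisfied by projections on a two-element set, then the same projections satisfy it on every domain, and we return them. Otherwise we run \algo{Solve} on $\mathcal{P}^c_{\mathcal{M}}(\Gamma)$ and answer positively exactly when it returns a solution.

A positive answer is clearly correct. Conversely, suppose that some conservative polymorphisms of $\Gamma$ satisfy $\mathcal{M}$. On each pair $B$, at least one of them is not a projection. By Post's classification~\cite{Post41}, an idempotent operation on a two-element set that is not a projection generates a semilattice, majority or minority operation. The same composition, carried out on $\mdom$, is a conservative polymorphism of $\Gamma$, so $B$ has a colour. Hence $\Gamma$ and $\mathcal{P}^c_{\mathcal{M}}(\Gamma)$ are conservatively tractable, and \algo{Solve} finds a solution. \qed
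\end{proof}

The instances arising in these meta-problems have domains of bounded size, a fact on which the method of~\cite{Car16} depends. The full strength of Theorem~\ref{thm:uniform} is needed for the instance $I$ in Theorem~\ref{thm:main}, whose domains are arbitrary.

\section{Conclusion}
\label{sec:conc}

The tractable side of the conservative dichotomy is tractable uniformly. One algorithm, made of arc consistency and Gaussian elimination modulo $2$, solves all its instances in polynomial time, and the same algorithm solves the conservative meta-problem of every linear strong Mal'tsev condition.

Our proof uses conservativity only for the operations $f$, $g$ and $h$, so closure of the subsets of size at most three is all it needs. This cannot be dropped altogether, since even singleton BLP+AIP fails on a tractable language over eight values~\cite{Zhuk25}. The next case is that of lists of size two. It includes every language with a minority polymorphism.

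\begin{question}
Is there a uniform polynomial-time algorithm for the tractable languages that contain all unary relations of size at most two?
\end{question}

Deciding a conservatively tractable instance is P-complete, as it includes Horn satisfiability. We do not know whether the same is true of the meta-problem.

\begin{question}
Is it P-complete to decide whether a given language is conservatively tractable?
\end{question}

\end{document}
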